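\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question*}{Question}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[On Morita's secondary classes]{On Morita's secondary classes and the Johnson filtration of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Morita's secondary characteristic classes $d_i$, of degree $4i-3$, are shown to be non-zero in the rational cohomology of the Johnson kernel for every $i$, once the genus is at least $24i-18$. This settles a problem posed by Morita. In a range of degrees growing linearly with the genus, these classes generate an exterior algebra, and they continue to do so on any prescribed stage of the Johnson filtration. The proof has two parts. (1) Products of commuting subgroups, and the values of the Johnson homomorphisms on their factors, control the action of the mapping class group on the homology of each stage. (2) Borel's stable classes for the symplectic group then force the secondary classes to be independent.
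\end{abstract}

\section{Introduction and preliminaries}

Let $\Sigma_g^b$ be a compact oriented surface of genus $g$ with $b\in\{0,1\}$ boundary components. Write $\pi$ for its fundamental group and $\M_g^b$ for its mapping class group. The descending central series of a group $G$ is written $\Gamma^1G\supset\Gamma^2G\supset\cdots$. The $s$-th stage $J_g^b(s)$ of the {\it Johnson filtration} is the kernel of the action of $\M_g^b$ on $\pi/\Gamma^{s+1}\pi$, an outer action if $b=0$. The first two stages are the {\it Torelli group} $\I_g^b$ and the {\it Johnson kernel} $\K_g^b$. Homology and cohomology have rational coefficients unless others are shown.

The odd Miller-Morita-Mumford class $e_{2i-1}\in H^{4i-2}(\M_g^b)$ vanishes on the Johnson kernel for two reasons. It is pulled back from the symplectic group, and it is a polynomial in the extended Johnson homomorphism. By comparing the two reasons, Morita \cite{Mo99} defined {\it secondary characteristic classes}
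$$d_i\in H^{4i-3}(\K_g^b),\qquad i\geq 1.$$
He posed the problem of proving that they are non-trivial; see \cite{Mo99,Mo06}. The object of this paper is to solve that problem.

What was known is as follows. The class $d_1$ is the core of the Casson invariant, and Morita showed that it is non-zero \cite{Mo89}. Its non-vanishing on the deeper stages of the filtration goes back to Hain \cite[\S14]{Hain}. To our knowledge, no $d_i$ with $i\geq2$ has been shown to be non-zero in any genus.

The analogous problem for the even classes $e_{2i}$ on the Torelli group was solved recently. Kupers and Randal-Williams \cite{KRW} reduced it to a finiteness property of $H_*(\I_g^b)$, which Gaifullin \cite{Ga26} then proved. For the deeper stages, there are finiteness theorems for the first homology group \cite{DP,EH,CEP,Ga25}. These do not reach the degrees in which $d_2,d_3,\dots$ live.

The definition of $d_i$, recalled in Section \ref{sec:johnson}, involves choices. The results below hold for all of them. Write $\Lambda[d_1,d_2,\dots]$ for the exterior algebra on one generator in each degree $4i-3$.

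\begin{thm}\label{thm:main}
Let $s\geq2$, $n\geq1$ and $g\geq3sn$. For $b\in\{0,1\}$, restriction of the secondary classes gives a map
$$\Lambda[d_1,d_2,\dots]\longrightarrow H^*(J_g^b(s))$$
which is injective in degrees at most $n$.
\end{thm}

The case $s=2$, $n=4i-3$ answers Morita's question.

\begin{cor}\label{cor:morita}
If $g\geq24i-18$, then $d_i\neq0$ in $H^{4i-3}(\K_g^b)$.
\end{cor}

\begin{remark}
A linear bound on the genus is the best that can be expected. The group $\K_g^0$ has cohomological dimension $2g-3$ \cite{BBM}, so $d_i$ vanishes on it when $g<2i$.
\end{remark}

A related method appears in a paper of Cohen, Heap and Pettet \cite{CHP} on automorphism groups of free groups. They restrict to a direct product of commuting subgroups, evaluate the Johnson homomorphisms on the descending central series of the factors, and apply the K\"unneth theorem. The classes they obtain are fragile: each dies on the next stage of the filtration. The secondary classes behave in the opposite way.

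\begin{cor}\label{cor:robust}
Let $s\geq2$ and $g\geq3(s+1)n$. No non-zero element of $\Lambda[d_1,d_2,\dots]$ of degree at most $n$ maps into the ideal of $H^*(J_g^b(s))$ generated by the classes of positive degree pulled back from $J_g^b(s)/J_g^b(s+1)$.
\end{cor}

Ingredients similar to those of \cite{CHP} are used here to constrain a module rather than to write down classes. They are combined with Gaifullin's use of homologous curves and bounded generation \cite{Ga26} to give the main technical step. A module over a group algebra is called {\it locally finite} if it is a union of finite dimensional submodules.

\begin{thm}\label{thm:finite}
If $s\geq2$, $g\geq3sn$ and $q<n$, then $H_q(J_g^1(s))$ is a locally finite $\M_g^1$-module.
\end{thm}

Section \ref{sec:johnson} reviews the Johnson homomorphisms and defines the $d_i$. The facts needed about the symplectic group are in Section \ref{sec:sp}. Section \ref{sec:small} isolates a property of modules over nilpotent groups, and Section \ref{sec:products} verifies it by means of commuting subgroups. Theorem \ref{thm:finite} is proved in Section \ref{sec:values}, and Theorem \ref{thm:main} in Section \ref{sec:last}.

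The following is left open.

\begin{question*}
Is there an explicit cycle in the Johnson kernel on which $d_2$ is non-zero?
\end{question*}

\section{The Johnson homomorphisms and the secondary classes}\label{sec:johnson}

Let $H=H_1(\Sigma_g^b;\Z)$ and $\Sp=\Sp_{2g}(\Z)$, with $g\geq3$. The following results of Johnson \cite{Jo80,Jo83,Jo85} are used for $b=1$.
\begin{enumerate}
\item The first Johnson homomorphism is an equivariant surjection $\tau:\I_g^1\to\Lambda^3H$ with kernel $\K_g^1$. It induces an isomorphism $H_1(\I_g^1)\cong\Lambda^3H\otimes\Q$, and it is natural for inclusions of subsurfaces with one boundary component.
\item The Johnson filtration is a central series of $\I_g^1$. The $j$-th Johnson homomorphism embeds $J_g^1(j)/J_g^1(j+1)$ equivariantly in $\mathrm{Hom}(H,H^{\otimes(j+1)})$.
\end{enumerate}

Next recall the two descriptions of $e_{2i-1}$. The standard representation of $\Sp$ determines a complex vector bundle over $B\Sp$. The component of degree $4i-2$ of its Chern character pulls back to a non-zero multiple of $e_{2i-1}$ \cite{Mo87}. Let
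$$x_i\in H^{4i-2}(\Sp)$$
be the multiple of that component which pulls back to $e_{2i-1}$.

Put $U=\Lambda^3H\otimes\Q$ if $b=1$, and $U=(\Lambda^3H/H)\otimes\Q$ if $b=0$. Morita \cite{Mo93} extended $\tau$ to a crossed homomorphism, which defines a class $k\in H^1(\M_g^b/\K_g^b;U)$. There is an $\Sp$-invariant linear form $\alpha_i$ on $U^{\otimes(4i-2)}$ such that $\alpha_i(k^{4i-2})$ also pulls back to $e_{2i-1}$ \cite{KM,Mo99}. Hence
$$\beta_i=x_i-\alpha_i(k^{4i-2})\in H^{4i-2}(\M_g^b/\K_g^b)$$
pulls back to zero on $\M_g^b$.

\begin{definition}[Morita]
Represent $\beta_i$ by a normalized cocycle, and write its pullback to $\M_g^b$ as $\delta c_i$. The restriction of $c_i$ to $\K_g^b$ is a cocycle, and $d_i$ is its class.
\end{definition}

Equivalently, represent $\beta_i$ by a based map $B(\M_g^b/\K_g^b)\to K(\Q,4i-2)$. The cochain $c_i$ gives a null-homotopy of its composite with the projection from $B\M_g^b$. On the fibre $B\K_g^b$, this null-homotopy is a map to $\Omega K(\Q,4i-2)$ which classifies $d_i$ up to sign.

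The map $\M_g^1\to\M_g^0$ preserves the Johnson filtration, and choices made for $b=0$ pull back to choices for $b=1$. So it suffices to prove Theorem \ref{thm:main} for $b=1$.

From now on fix $s\geq2$, and write
$$\Sigma=\Sigma_g^1,\quad \M=\M_g^1,\quad \I=\I_g^1,\quad J=J_g^1(s),\quad Q=\M/J,\quad N=\I/J.$$
Thus $Q/N=\Sp$. By (2), the group $N$ is finitely generated and nilpotent, with $\Gamma^sN=1$.

For a primitive vector $y\in H$, let $t_y\in\Sp$ be the transvection along $y$. It is the image of the Dehn twist $T_c$ about any curve $c$ in the class $y$. Let $N_y\subset Q$ be the preimage of $\langle t_y\rangle$. Since $t_y$ acts unipotently on each quotient in (2), the group $N_y$ is nilpotent as well.

If $S\subset\Sigma$ is a connected subsurface with one boundary component, its groups $\M(S)$, $\I(S)$ and $J(S)$ are regarded as subgroups of $\M$. The group $\pi_1(S)$ is a free factor of $\pi$, and $\M(S)$ fixes a complementary factor. Hence $J(S)=J\cap\M(S)$.

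\section{Properties of the symplectic group}\label{sec:sp}

Three known theorems are quoted first.

\begin{thm}[Tavgen \cite{Ta}]\label{thm:tavgen}
There are primitive vectors $y_1,\dots,y_l$ such that $\Sp=\langle t_{y_1}\rangle\cdots\langle t_{y_l}\rangle$.
\end{thm}

Tavgen's theorem is stated for root subgroups. A long root subgroup is generated by a transvection. A short root subgroup is generated by a product $t_{y+z}t_y^{-1}t_z^{-1}$ of commuting transvections, so the form above follows.

\begin{thm}[Bass-Milnor-Serre {\cite[\S16]{BMS}}]\label{thm:bms}
A finite dimensional representation over $\Q$ of a subgroup of finite index in $\Sp$ agrees, on some smaller subgroup of finite index, with an algebraic representation of $\Sp_{2g}$ defined over $\Q$.
\end{thm}

\begin{thm}[Borel \cite{Bo}; for the range see \cite{Ts}]\label{thm:borel}
Let $L\subset\Sp$ have finite index, and let $W$ be a finite dimensional representation of $L$ over $\Q$. Then
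$$\Q[x_1,x_2,\dots]\otimes W^L\longrightarrow H^*(L;W)$$
is an isomorphism in degrees at most $g-2$.
\end{thm}

The references treat algebraic $W$. For general $W$, use Theorem \ref{thm:bms} to find a normal subgroup $L'\subset L$ of finite index on which $W$ is algebraic, and take $L/L'$-invariants.

\begin{lem}\label{lem:section}
The map $Q\to\Sp$ has a homomorphic section $\sigma$ over some subgroup $L$ of finite index. If $g\geq4$, then $\beta_i$ pulls back to $x_i$ under the composite $L\to Q\to\M/\K_g^1$.
\end{lem}

\begin{proof}
The group $Q$ acts faithfully on the rational Malcev Lie algebra of $\pi/\Gamma^{s+1}\pi$ and preserves a lattice there. Integer points below refer to this lattice. Let $\mathbf N\subset\mathbf Q$ be the Zariski closures of $N\subset Q$. The group $\mathbf N$ is normal and unipotent, and it acts trivially on $H$. Being Zariski dense in $\mathbf N$, the group $N$ has finite index in $\mathbf N(\Z)$.

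By Theorem \ref{thm:bms}, the homomorphism $\Sp=Q/N\to\mathbf Q/\mathbf N$ agrees on a subgroup $L_0$ of finite index with a morphism of algebraic groups over $\Q$. By the Levi decomposition, this morphism lifts to a morphism $\sigma:\Sp_{2g}\to\mathbf Q$ over $\Q$. After shrinking $L_0$, assume that $\sigma(L_0)\subset\mathbf Q(\Z)$. Then $\sigma(L_0)\subset\mathbf N(\Z)Q$, and $Q$ has finite index in $\mathbf N(\Z)Q$. Take $L=L_0\cap\sigma^{-1}(Q)$.

Theorem \ref{thm:borel} gives $H^1(L;U)=0$. Hence $k$ pulls back to zero on $L$, and the second statement follows.
\end{proof}

\begin{lem}\label{lem:acyclic}
Let $g\geq n+4$, and let $r$ be the largest integer with $4r-3\leq n$. Let $Y$ be the homotopy fibre of a map
$$BL\longrightarrow\prod_{i=1}^rK(\Q,4i-2)$$
which classifies $x_1,\dots,x_r$. If $V$ is a locally finite $L$-module, with linear dual $V^*$, then $H^p(Y;V^*)=0$ for $0<p\leq n+1$.
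\end{lem}

\begin{proof}
Since $H^p(Y;V^*)$ is dual to $H_p(Y;V)$, and homology commutes with unions, it suffices to treat a finite dimensional $W=V^*$. Let $Y_j$ be the homotopy fibre of the first $j$ coordinates of the map. The claim is that
$$\Q[x_{j+1},x_{j+2},\dots]\otimes W^L\longrightarrow H^*(Y_j;W)$$
is bijective in degrees at most $n+1$ and injective in degree $n+2$. For $j=0$ this follows from Theorem \ref{thm:borel}.

The principal fibration $Y_j\to Y_{j-1}$ has fibre $K(\Q,4j-3)$, a rational homology sphere. It therefore has a Gysin sequence with coefficients in $W$, with Euler class $x_j$. By induction, multiplication by $x_j$ on $H^*(Y_{j-1};W)$ is injective whenever its target has degree at most $n+2$. So $H^p(Y_j;W)$ equals the cokernel of this multiplication for $p\leq n+1$, and contains it for $p=n+2$. This proves the claim.

Finally $Y=Y_r$, and $x_{r+1}$ has degree $4r+2\geq n+2$.
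\end{proof}

\section{Modules over nilpotent groups}\label{sec:small}

In this section $P$ is a nilpotent group, and $\mathcal B$ is a family of subgroups of $P$ closed under conjugation. All modules are vector spaces over $\Q$.

\begin{definition}
Let $P'$ be a subgroup of $P$. A $P'$-module is {\rm small} with respect to $\mathcal B$ if each of its non-zero subquotients contains a non-zero vector fixed by some $B\in\mathcal B$ with $B\subset P'$.
\end{definition}

For example, a trivial module over a member of $\mathcal B$ is small.

\begin{lem}\label{lem:small}\
\begin{enumerate}
\item Subquotients, extensions and arbitrary sums of small $P'$-modules are small.
\item Suppose that a $P$-module is spanned by subspaces $V_\alpha$, each of which is a small module over some subgroup $P_\alpha$. Then it is a small $P$-module.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The statement for subquotients is immediate. Let $V$ be an extension of $V_2$ by $V_1$, and let $V'/V''$ be a non-zero subquotient of $V$. The image of $V'\cap V_1$ in $V'/V''$ is a subquotient of $V_1$. If this image is zero, then $V'/V''$ is a subquotient of $V_2$. In either case there is a fixed vector as required. For sums, note that a cyclic submodule of a subquotient of a sum is a subquotient of a finite direct sum.

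(2) By (1), it suffices to show that the $P$-module generated by one $V_\alpha$ is small. Every subgroup of a nilpotent group is subnormal. So it suffices to pass from a small $P'$-module $V$ to the $P''$-module it generates, where $P'$ is normal in $P''$.

That module is the sum of the $uV$ for $u\in P''$. Each $uV$ is a small $P'$-module, because $u$ normalizes $P'$ and preserves $\mathcal B$. The sum is therefore small over $P'$, and hence over $P''$.
\end{proof}

\begin{lem}\label{lem:spectral}
Let $J\subset\widetilde P\subset\M$, with $\widetilde P/J=P$. Suppose that $\widetilde P$ acts on a simplicial complex $X$ whose reduced homology vanishes in degrees less than $q$. If the $P$-modules $H_{q-p}(J;C_p(X))$ are small for $0\leq p\leq q$, then so is $H_q(J)$.
\end{lem}

\begin{proof}
The spectral sequence for equivariant homology,
$$E^1_{p,m}=H_m(J;C_p(X))\Longrightarrow H^J_{p+m}(X),$$
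consists of $P$-modules. By Lemma \ref{lem:small}(1), the module $H^J_q(X)$ is small. The hypothesis on $X$ makes $H^J_q(X)\to H_q(J)$ surjective.
\end{proof}

In both applications, the stabilizer $J_\Delta$ of a simplex $\Delta$ fixes its vertices. Shapiro's lemma then identifies $E^1_{p,m}$ with the direct sum of the $H_m(J_\Delta)$, one for each $J$-orbit of $p$-simplices. An element of $\widetilde P$ which fixes the vertices of $\Delta$ acts on $H_m(J_\Delta)$ by conjugation.

One more elementary fact is needed.

\begin{lem}\label{lem:extension}
Over a finitely generated group, an extension of locally finite modules is locally finite.
\end{lem}

\begin{proof}
Let $V_0\subset V$, with $V_0$ and $V/V_0$ locally finite. Let $W\subset V$ be a finite dimensional subspace whose image in $V/V_0$ is a submodule. There is a finite dimensional submodule $W_0\subset V_0$ such that the generators of the group and their inverses carry $W$ into $W+W_0$. Then $W+W_0$ is a submodule. Every vector of $V$ lies in such a $W$.
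\end{proof}

\section{On products of commuting subgroups}\label{sec:products}

The aim of this section is to show that $H_q(J)$ is small in two different senses. Each comes from a complex whose stabilizers contain commuting subgroups.

For a primitive $y\in H$, the {\it complex of homologous curves} $C_y$ is the full subcomplex of the curve complex spanned by the curves in the class $\pm y$.

\begin{thm}[Minahan \cite{Mi}]\label{thm:minahan}
For the closed surface of genus $g$, the reduced homology of $C_y$ vanishes in degrees at most $g-3$.
\end{thm}

The same then holds for $\Sigma$. Indeed, capping the boundary gives a simplicial map of curve complexes whose point preimages are trees \cite[\S7]{KLS}, and $C_y(\Sigma)$ is the full preimage of $C_y(\Sigma_g^0)$.

\begin{prop}\label{prop:twists}
If $q\leq g-2$, then $H_q(J)$ is a small $N_y$-module with respect to the images of the groups $\langle T_c\rangle$, where $c$ is a vertex of $C_y$.
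\end{prop}

\begin{proof}
The preimage of $N_y$ in $\M$ acts on $C_y(\Sigma)$. The curves of a simplex $\Delta$ cut $\Sigma$ into pieces arranged in a cycle. This cycle is oriented by $y$, and one of its pieces contains $\partial\Sigma$. Hence $J_\Delta$ fixes every curve $c$ of $\Delta$.

The twist $T_c$ therefore commutes with $J_\Delta$. It also fixes the vertices of $\Delta$, so it acts trivially on the summand $H_m(J_\Delta)$. Now apply Lemmas \ref{lem:small}(2) and \ref{lem:spectral}.
\end{proof}

Fix $h\geq1$ and an open interval in $\partial\Sigma$. A {\it tethered subsurface} is a subsurface of genus $h$ with one boundary component, together with an arc outside it joining it to the interval. Let $X_h$ be the complex whose simplices are sets of isotopy classes of tethered subsurfaces which can be made disjoint.

\begin{thm}[Putman \cite{Pu}; for $h=1$, Hatcher-Vogtmann \cite{HV}]\label{thm:putman}
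The complex $X_h$ is $\frac{g-2h-1}{h+1}$-connected.
\end{thm}

The subsurfaces may be given parametrizations, as in \cite{Pu}. Choosing one for each vertex exhibits $X_h$ as a retract of the parametrized complex, so the theorem holds as stated.

Let $\Delta$ be a $p$-simplex with subsurfaces $S_0,\dots,S_p$. These are ordered by their tethers along the interval, so the stabilizer of $\Delta$ fixes its vertices. Let $S'$ be the complement of a neighborhood of the tethered subsurfaces. It has genus $g-(p+1)h$ and one boundary component, and $\Sigma$ is a boundary connected sum of $S'$ and the $S_l$.

The stabilizer of $\Delta$ in $\M$ is $\M(S_0)\times\cdots\times\M(S_p)\times\M(S')$. It acts factor by factor on the corresponding free product decomposition of $\pi$. Thus
\begin{equation}\label{eq:product}
J_\Delta=J(S_0)\times\cdots\times J(S_p)\times J(S').
\end{equation}

\begin{prop}\label{prop:products}
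If $g\geq(h+1)q+h$, then $H_q(J)$ is a small $N$-module with respect to the images of the groups $\I(S)$, where $S\subset\Sigma$ has genus $h$ and one boundary component.
\end{prop}

\begin{proof}
Induct on $q$, for all $g$ at once. For $q=0$ the module is trivial. For $q\geq1$, Theorem \ref{thm:putman} shows that $X_h$ is $(q-1)$-connected, so Lemma \ref{lem:spectral} applies.

By \eqref{eq:product} and the K\"unneth theorem, $H_{q-p}(J;C_p(X_h))$ is spanned by subspaces
$$V=H_{q_0}(J(S_0))\otimes\cdots\otimes H_{q_p}(J(S_p))\otimes H_{q'}(J(S')),$$
where $q_0+\cdots+q_p+q'=q-p$. Each of the groups $\I(S_l)$ and $\I(S')$ preserves $V$ and acts only on its own tensor factor. There are two cases.

If some $q_l=0$, then $\I(S_l)$ acts trivially on $V$.

If every $q_l\geq1$, then $q'\leq q-p-1$. The genus of $S'$ is at least
$$(h+1)q+h-(p+1)h\ \geq\ (h+1)q'+h.$$
By induction, $H_{q'}(J(S'))$ is small over $\I(S')/J(S')\subset N$. So is $V$, which is a direct sum of copies of it.

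In both cases $V$ is a small module over a subgroup of $N$. Lemma \ref{lem:small}(2) completes the proof.
\end{proof}

\section{Values of the Johnson homomorphisms on the factors}\label{sec:values}

Set $h=3(s-1)$, and assume that $g\geq3sn$ and $q<n$. Then Propositions \ref{prop:twists} and \ref{prop:products} both apply to $H_q(J)$. The next lemma says that a single factor $\I(S)$ sees the whole descending central series of $N$, up to symmetry. Write
$$\mathrm{gr}_j=(\Gamma^jN/\Gamma^{j+1}N)\otimes\Q.$$

\begin{lem}\label{lem:values}
Let $1\leq j\leq s-1$, and let $S\subset\Sigma$ have genus $h$ and one boundary component. Transvections act unipotently on $\mathrm{gr}_j$. The classes of $j$-fold commutators of elements of $\I(S)$ generate $\mathrm{gr}_j$ as an $\Sp$-module.
\end{lem}

\begin{proof}
Since $H_1(\I)=U$, iterated commutators define an equivariant surjection $U^{\otimes j}\to\mathrm{gr}_j$. This gives the first statement.

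By naturality, $\tau(\I(S))=\Lambda^3H_1(S;\Z)$. So the commutators in question span the image of $(\Lambda^3H_1(S))^{\otimes j}$. Extend a symplectic basis of $H_1(S;\Z)$ to one of $H$. A tensor product of $j$ basis monomials of $U$ involves at most $3j\leq h$ of the $g$ hyperbolic pairs. A permutation of the pairs, which is an element of $\Sp$, moves it into $(\Lambda^3H_1(S))^{\otimes j}$.
\end{proof}

\begin{prop}\label{prop:fixed}
Let $V$ be a non-zero subquotient of the $Q$-module $H_q(J)$. Then $V^B\neq0$ for some subgroup $B\subset N$ of finite index which is normal in $Q$.
\end{prop}

\begin{proof}
The proof constructs subgroups $B_j\subset\Gamma^jN$ of finite index, normal in $Q$, with $V^{B_j}\neq0$. It proceeds by descending induction from $B_s=1$, and then $B=B_1$.

Suppose that $B_{j+1}$ is given, and replace $V$ by its $Q$-submodule $V^{B_{j+1}}$. Let $A$ be the intersection of $\Gamma^jN/B_{j+1}$ with the center of $N/B_{j+1}$. Each of the finitely many generators of $N/B_{j+1}$ has only finitely many conjugates under $\Gamma^jN$, because $\Gamma^{j+1}N/B_{j+1}$ is finite. Hence $A$ has finite index in $\Gamma^jN/B_{j+1}$. Thus $A$ is a finitely generated abelian group, $Q$ acts on it through $\Sp$, and $A\otimes\Q=\mathrm{gr}_j$.

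The ring $\Q[A]$ is commutative and noetherian. Choose an ideal $\p$ which is maximal among the annihilators of non-zero vectors of $V$. Then $\p$ is prime. The space
$$V(\p)=\{v\in V:\p v=0\}$$
is a non-zero $N$-submodule, and each of its non-zero vectors has annihilator exactly $\p$.

The translates of $\p$ under $\Sp$ are also maximal annihilators. Distinct translates $\p_1,\dots,\p_m$ are therefore incomparable primes, and the sum of the $V(\p_l)$ is direct. Indeed, an element of $\p_2\cdots\p_m$ outside $\p_1$ acts injectively on $V(\p_1)$ and kills the other summands.

Consider the subgroup $A_\p=\{a\in A:a-1\in\p\}$. Two facts about it are checked next.

\smallskip
{\it The subspace $A_\p\otimes\Q$ is $\Sp$-invariant.} Fix a primitive $y$. The sum of the spaces $V(t_y^m\p)$, for $m\in\Z$, is a non-zero $N_y$-submodule. By Proposition \ref{prop:twists}, it contains a non-zero vector fixed by a twist $T_c$ which lifts $t_y$. This vector has finitely many non-zero components, and $T_c$ permutes them. Hence $t_y^m\p=\p$ for some $m\geq1$.

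It follows that $t_y^m$ preserves $A_\p\otimes\Q$. Since $t_y$ is unipotent on $\mathrm{gr}_j$, it is a polynomial in $t_y^m$,  with rational coefficients. So $t_y$ preserves this subspace too. The transvections $t_y$ generate $\Sp$.

\smallskip
{\it The subspace $A_\p\otimes\Q$ contains the commutators of one factor.} By Proposition \ref{prop:products}, some non-zero $v\in V(\p)$ is fixed by a group $\I(S)$ with $S$ of genus $h$. Every $j$-fold commutator of elements of $\I(S)$ has a positive power $a$ in $A$. Then $(a-1)v=0$, so $a\in A_\p$.

\smallskip
By Lemma \ref{lem:values}, these two facts give $A_\p\otimes\Q=\mathrm{gr}_j$. So for some $m\geq1$, the group $A_\p$ contains the subgroup $A^m$ of $m$-th powers, and $A^m$ acts trivially on $V(\p)$. Take $B_j$ to be the preimage of $A^m$ in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $V$ be the quotient of $H_q(J)$ by its largest locally finite $Q$-submodule. By Lemma \ref{lem:extension}, $V$ has no non-zero finite dimensional submodule. Suppose that $V\neq0$. Proposition \ref{prop:fixed} then gives a non-zero $Q$-submodule $W=V^B$.

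First, $W$ is locally finite over each $N_y$. If not, its quotient by the largest locally finite $N_y$-submodule is non-zero. By Proposition \ref{prop:twists}, that quotient contains a non-zero vector fixed by some $T_c$. The twist $T_c$ generates a subgroup of finite index in $N_y/B$, so this vector generates a finite dimensional $N_y$-module. That contradicts Lemma \ref{lem:extension}.

Theorem \ref{thm:tavgen} gives $Q=N_{y_1}\cdots N_{y_l}$. Applying these factors one at a time shows that each vector of $W$ generates a finite dimensional $Q$-module. This is a contradiction, so $V=0$.
\end{proof}

\section{The last step}\label{sec:last}

Let $\sigma:L\to Q$ be the section of Lemma \ref{lem:section}, and let $G\subset\M$ be the preimage of $\sigma(L)$. There is an extension
$$1\longrightarrow J\longrightarrow G\longrightarrow L\longrightarrow1.$$
The following statement is sharper than Theorem \ref{thm:main}.

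\begin{thm}\label{thm:free}
If $g\geq3sn$, then restriction and cup product give a map
$$H^*(G)\otimes\Lambda[d_1,d_2,\dots]\longrightarrow H^*(J)^L$$
which is an isomorphism in degrees at most $n$.
\end{thm}

\begin{proof}
Note that $g\geq6n\geq n+4$. Let $r$ be as in Lemma \ref{lem:acyclic}, and put $\Pi=\prod_{i\leq r}K(\Q,4i-2)$. By Lemma \ref{lem:section}, the composite
$$\beta:\ BL\longrightarrow B(\M/\K_g^1)\xrightarrow{(\beta_1,\dots,\beta_r)}\Pi$$
classifies $x_1,\dots,x_r$. Let $Y$ be its homotopy fibre. Pulling back the fibration $f:BG\to BL$ to $Y$ gives a fibration
$$BJ\longrightarrow E\longrightarrow Y.$$
The cohomology of $E$ is now computed in two ways.

A point of $E$ is a pair $(e,\gamma)$, where $e\in BG$ and $\gamma$ is a path in $\Pi$ from the base point to $\beta f(e)$. The null-homotopies given by the cochains $c_i$ supply one such path $\nu(e)$, depending continuously on $e$. So
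$$(e,\gamma)\longmapsto(e,\ \nu(e)\gamma^{-1})$$
is a homotopy equivalence $E\to BG\times\Omega\Pi$. Therefore
$$H^*(E)\cong H^*(G)\otimes\Lambda[\iota_1,\dots,\iota_r],$$
where $\iota_i$ is the fundamental class of $K(\Q,4i-3)$. On the fibre $BJ$ the path $\gamma$ is constant, so $\iota_i$ restricts to $\pm d_i$.

It remains to show that $H^m(E)\to H^m(J)^L$ is an isomorphism for $m\leq n$. Consider the Serre spectral sequence
$$E_2^{p,q}=H^p(Y;H^q(J))\Longrightarrow H^{p+q}(E).$$
The group $\pi_1(Y)$ acts on the coefficients through its surjection onto $L$, so $E_2^{0,m}=H^m(J)^L$. Theorem \ref{thm:finite} and Lemma \ref{lem:acyclic} give
$$E_2^{p,q}=0\qquad\text{for } 0<p\leq n+1 \text{ and } q\leq n-1.$$
For $m\leq n$, this range contains every other term of total degree $m$. It also contains the target of every differential leaving $E_2^{0,m}$. The theorem follows.
\end{proof}

Theorem \ref{thm:free} implies Theorem \ref{thm:main} for $b=1$, and hence for $b=0$ by Section \ref{sec:johnson}. Corollary \ref{cor:morita} is a special case.

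For Corollary \ref{cor:robust}, observe that the ideal in question restricts to zero on $J_g^b(s+1)$. By Theorem \ref{thm:main}, no non-zero element of $\Lambda[d_1,d_2,\dots]$ of degree at most $n$ does so.

\section{Further comparison with earlier work}

For the Torelli group, all the twists $T_c$ with $c$ in the class $y$ induce the same operator on homology. The spectral sequence of Proposition \ref{prop:twists} then shows directly that this operator is unipotent. That observation, and its combination with Tavgen's theorem, are due to Gaifullin \cite{Ga26}. Applying Borel's theorem once such a finiteness property is known follows Kupers and Randal-Williams \cite{KRW}.

For $s\geq2$ these twists have infinitely many different images in $Q$, and the infinite nilpotent group $N$ also acts. The twists are used here only to show that the subspace $A_\p\otimes\Q$ is invariant. The products \eqref{eq:product}, which resemble those of \cite{CHP}, show that it is large enough to be everything. In homological degree one, the strategy of setting commuting elements against arithmetic symmetry appears in \cite{EH,CEP,Ga25}, following the use of that symmetry in \cite{DP}.

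Hain's argument for $d_1$ rests on the fact that $x_1$ determines a non-trivial central extension of the symplectic group \cite{Hain}. The fibration $Y\to BL$ plays the part of that extension for all the $x_i$ at once.

\end{document}
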